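\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\sing}{{\mathrm{s}}}
\newcommand{\dip}{\upsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\OO}{\mathcal{O}}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic completeness in the energy space]{Asymptotic completeness in the energy space for the two-component Camassa--Holm system}
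\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Camassa--Holm system, modified scattering, generalized indefinite strings, trace formulas}
\subjclass[2020]{Primary 37K15, 35B40; Secondary 34L25, 35Q55}

\begin{abstract}
We determine the radiation emitted by an arbitrary finite energy conservative solution of the two-component Camassa--Holm system on a constant density background. Up to solitary waves and an error that vanishes in the energy norm, the solution is a linear wave with a slowly varying phase correction, and its amplitude is an explicit function of the transmission coefficient. No weighted decay, smoothness, smallness or spectral assumption is needed. The proof rests on a nonlinear stationary phase principle that holds at Lebesgue points of the spectral data. The same principle gives the corresponding asymptotics in $L^2(\R)$ for every $L^2$ solution of the defocusing cubic nonlinear Schr\"odinger equation.
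\end{abstract}

\maketitle

\section{Introduction}

This article is about the long-time behavior of the two-component Camassa--Holm system \cite{caho93,coiv08}
\begin{align}\label{eq2CH}
 u_t - u_{xxt} & = 2u_x u_{xx} - 3uu_x + u u_{xxx} - \rho \rho_x, & \rho_t & = - (u\rho)_x,
\end{align}
on the background $u=0$, $\rho=1$. Its energy space $\D$ consists of all pairs $(u,\dip)$, where $u$ is real-valued and $\dip=\rho^2dx+\dip_\sing$ is a non-negative Borel measure on $\R$ with $\rho\geq0$ and singular part $\dip_\sing$, such that
\begin{align}
 \En = \|u\|_{H^1(\R)}^2+\|\rho-1\|_{L^2(\R)}^2+\dip_\sing(\R)<\infty.
\end{align}
Grunert, Holden and Raynaud \cite{ghr} constructed a global conservative flow on $\D$, in which $\dip_\sing$ stores the energy that concentrates when waves break. The associated isospectral problem is
\begin{align}\label{eqISP}
 -g''+\frac14 g & = z\,\omega\, g+z^2\dip\, g, & \omega & =u-u''.
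\end{align}
Eckhardt, Kostenko and Kukuljan \cite{ekk} proved that, for every pair in $\D$, its essential spectrum is the set $\Sigma=(-\infty,-1/2]\cup[1/2,\infty)$ and its absolutely continuous spectrum has multiplicity two on $\Sigma$. Our main result identifies the wave that this part of the spectrum generates.

Denote by $\lambda_1,\lambda_2,\ldots$ the eigenvalues of \eqref{eqISP} in $(-1/2,1/2)$, by $\tau$ the squared modulus of the transmission coefficient (see \eqref{eqtau}), and by $(u_c,\rho_c)$ the solitary wave of speed $c$ (see Example~\ref{exaSol}). We parametrize $\Sigma$ by $\lambda=1/(2\cos\theta)$ with $\theta\in[0,\pi]$.

\begin{theorem}\label{thmMain}
Let $(u,\dip)$ be the conservative solution with arbitrary initial data in $\D$ and put $c_j=1/(2\lambda_j)$. Then there are positions $x_j(t)=c_jt+o(t^{1/2})$, integers $N(t)$ tending to the (possibly infinite) number of eigenvalues, and smooth real-valued functions $\Theta(t,\cdot\,)$ on $[0,\pi]$ with
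\begin{align}\label{eqSlow}
 \|\partial_\theta\Theta(t,\cdot\,)\|_\infty & =o(t^{1/2}), & \|\partial^2_\theta\Theta(t,\cdot\,)\|_\infty & =o(t),
\end{align}
such that, as $t\to\infty$, the total mass of $\dip_\sing$ tends to zero and
\begin{align}\label{eqMain}\begin{split}
 \begin{pmatrix}u\\ \rho-1\end{pmatrix}(x,t) & = \sum_{j\leq N(t)}\begin{pmatrix}u_{c_j}\\ \rho_{c_j}-1\end{pmatrix}(x-x_j(t)) \\
 & \quad +\frac1\pi\re\int_0^\pi\begin{pmatrix}\cos\theta\\1\end{pmatrix}|\tan\theta|\sqrt{\log\frac1\tau}\;\E^{\I(x\tan\theta-t\sin\theta+\Theta(t,\theta))}d\theta+o(1)
\end{split}\end{align}
in the norm of $H^1(\R)\times L^2(\R)$.
\end{theorem}

\noindent
If $\Theta$ did not depend on $t$, the integral would be an exact solution of the linearized system. Hence Theorem~\ref{thmMain} is a statement of asymptotic completeness with a modified free evolution. It allows vacuum, wave breaking, infinitely many eigenvalues and embedded singular spectrum. The amplitude of the radiation is explicit. The correction $\Theta$ depends on the solution, and we obtain neither a closed formula for it nor a rate of convergence.

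Oscillatory asymptotics of this kind go back to Zakharov and Manakov \cite{zama}. They were made rigorous by the steepest descent method of Deift and Zhou \cite{dezh93}, which was applied to the Camassa--Holm equation in \cite{bkst} for smooth, rapidly decaying data without wave breaking. The refinements of this method \cite{dezh03,do} still require some smoothness of the reflection coefficient, and thus weighted decay of the data. Weights also enter the perturbative approach \cite{hana} and the recent soliton resolution theorem for the Benjamin--Ono equation \cite{ggm}. Without weights, one has asymptotic stability of smooth Camassa--Holm solitons \cite{cllw} and global space-time bounds for cubic equations \cite{ifta}, but these results do not describe the radiation. The obstacles to inverse scattering for square integrable data are discussed in \cite{ek25,ry}. To our knowledge, the radiation has not been identified in norm for all square integrable data even for the defocusing nonlinear Schr\"odinger equation. We do this in Theorem~\ref{thmNLS}.

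We do not solve an inverse problem and use two ingredients instead. The first one is an exact trace formula on the line. It sharpens the inequalities of Deift--Killip type \cite{deki} behind \cite{ekk}. Its half-line version is due to Eckhardt and Kostenko \cite{ek24}, and our proof follows the method of Killip and Simon \cite{kisi}. The second ingredient is the main new point. We magnify the spectral parameter by $t^{1/2}$ around the stationary point that belongs to the ray $x=vt$. Jensen's inequality yields two lower bounds for the Weyl solutions, and these bounds alone force every limit to be the parabolic cylinder model of Its \cite{its}. This shows that almost every ray carries at least the expected wave. The trace formula leaves no energy for anything else. Rescaling at points where Weyl--Titchmarsh functions have boundary values is an idea from the theory of universality limits \cite{els}, and the use of Jensen's inequality is close to the entropy method of Bessonov and Denisov \cite{bede}.

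The article is organized as follows. Section~\ref{secPre} introduces the flow and its Lax pair. Section~\ref{secRes} describes the two kinds of model solutions and states the two ingredients (Theorem~\ref{thmTF} and Theorem~\ref{thmRay}), which are proved in Sections~\ref{secTF} and~\ref{secRay}. They are combined in Section~\ref{secMain}. The last section treats the nonlinear Schr\"odinger equation.

\section{The conservative Camassa--Holm flow}\label{secPre}

For a pair $(u,\dip)$ in $\D$ we set
\begin{align}
 w & =u+u', & n & =\rho-1, & \en & =(w^2+n^2)\,dx+\dip_\sing.
\end{align}
The map $u\mapsto w$ is an isometry from $H^1(\R)$ onto $L^2(\R)$, so the measure $\en$ has total mass $\En$. With $\psi_1=g$ and $z\psi_2=g'+(1/2-zw)g$, equation \eqref{eqISP} becomes the following system for $\Psi=(\psi_1,\psi_2)$:
\begin{align}\label{eqSys}
 \psi_1' & =(zw-\tfrac12)\psi_1+z\psi_2, & \psi_2' & =-z(w^2+\dip)\psi_1+(\tfrac12-zw)\psi_2.
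\end{align}
Here $\psi_1$ is continuous and $\psi_2$ is taken left-continuous. A star stands for complex conjugation, a dot for differentiation in $z$, and $\wedge$ for the determinant of two vectors. The \emph{flux} $\langle\Psi\rangle=\im(\psi_1^\ast\psi_2)$ is invariant under $SL_2(\R)$ and satisfies
\begin{align}\label{eqFlux}
 \langle\Psi\rangle'=-\im z\,\bigl(|\psi_2+w\psi_1|^2+\dip|\psi_1|^2\bigr).
\end{align}

On $\Omega=\C\backslash\Sigma$ we define
\begin{align}
 \kappa(z) & =\sqrt{1/4-z^2}, & \zeta(z) & =\frac{z}{1/2+\kappa(z)}, & k(z) & =\I\kappa(z),
\end{align}
where $\re\kappa>0$. Boundary values on $\Sigma$ are always taken from the upper half-plane $\C_+$, so that $\zeta=\E^{\I\theta}$ and $2k=\tan\theta$ at $\lambda=1/(2\cos\theta)$. When $\en=0$, the system has the solutions $\E^{-\kappa x}(1,\zeta)$ and $\E^{\kappa x}(\zeta,1)$. In general, the transfer matrices over $[x,x+1)$ tend to the free one as $|x|\to\infty$. By the Poincar\'e--Perron theorem, for $z\in\Omega$ there are non-trivial \emph{Weyl solutions} $\Psi_\pm$ that are bounded near $\pm\infty$, and they are unique up to scalar multiples. They decay exponentially at $\pm\infty$, their directions tend to the free ones there, and they can be chosen locally analytic in $z$.

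By \eqref{eqFlux}, the quotients
\begin{align}
 m_+ & =\psi_{+,2}/\psi_{+,1}, & m_- & =\psi_{-,1}/\psi_{-,2}
\end{align}
are Herglotz--Nevanlinna functions. They are meromorphic on $\Omega$ and vanish at $z=0$. The Riccati equation
\begin{align}\label{eqRic}
 m_+'=m_+-z\bigl(\dip+(w+m_+)^2\bigr)
\end{align}
and its counterpart for $m_-$ give
\begin{align}\label{eqmdot}
 \dot m_+(0) & =\int_{[x,\infty)}\E^{x-s}\bigl(w(s)^2ds+d\dip(s)\bigr), & \dot m_-(0) & =1.
\end{align}
The eigenvalues $\lambda_j$ are the zeros of $\Psi_+\wedge\Psi_-$ in $\Omega$. If $\Psi=\Psi_+=\Psi_-$ at $\lambda_j$, then the derivative of this Wronskian at $\lambda_j$ is, up to sign,
\begin{align}\label{eqNorm}
 \int_\R(\psi_2+w\psi_1)^2dx+\int_\R\psi_1^2\,d\dip.
\end{align}
In particular, the zeros are simple. Almost everywhere on $\Sigma$ we define
\begin{align}\label{eqtau}
 \tau=\frac{4\,\im m_+\,\im m_-}{|1-m_+m_-|^2}=\frac{4\,|\langle\Psi_+\rangle\langle\Psi_-\rangle|}{|\Psi_+\wedge\Psi_-|^2}\in[0,1].
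\end{align}

We now recall the flow from \cite[Sections~3--5]{ghr}. It is defined by functions $X$, $U$, $R$, $h$, $P$, $Q$ of a label $\xi\in\R$ and of $t\geq0$ that satisfy
\begin{align}\label{eqLag}\begin{split}
 & X_t=U,\qquad U_t=-Q,\qquad R_t=0,\qquad h_t=2(U^2-P)U_\xi,\\
 & P_\xi=QX_\xi,\qquad Q_\xi=(P-U^2)X_\xi-h/2,\qquad X_\xi h=U_\xi^2+R^2.
\end{split}\end{align}
(In the notation of \cite{ghr}, these are $X=y$ and $R=r$, and our $h$ is $h+2r-y_\xi$.) On bounded time intervals, the energy and the functions $X-\xi$, $X_\xi$, $U$, $U_\xi$, $R$, $h$, $P$, $Q$ are bounded. The map $X(\,\cdot\,,t)$ is non-decreasing, we have $U=u\circ X$, and $X$ pushes $R\,d\xi$ and $h\,d\xi$ forward to $\rho\,dx$ and $u_x^2dx+\dip$, respectively.

Put $W=U_\xi+UX_\xi$, $H=h+2UU_\xi+U^2X_\xi$ and $\Pi=P+Q-U^2/2$. Then \eqref{eqLag} implies
\[
 W_t=-\Pi_\xi=H/2-\Pi X_\xi,\qquad H_t=UH-2\Pi W,\qquad X_\xi H-W^2=R^2.
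\]
The first two relations are the compatibility conditions for
\begin{align}\label{eqLax}
 \Psi_\xi & =\begin{pmatrix}zW-\frac12X_\xi & zX_\xi\\ -zH & \frac12X_\xi-zW\end{pmatrix}\Psi, &
 \Psi_t & =\begin{pmatrix}\frac1{4z}-\frac U2 & -\frac12\\ \Pi & \frac U2-\frac1{4z}\end{pmatrix}\Psi.
\end{align}
The first equation is \eqref{eqSys} written in labels, where a point $x$ corresponds to the smallest label with $X=x$.

We thus obtain a fundamental matrix $M(z;x,t)$ of \eqref{eqLax} with $M(z;0,0)=I$. It is analytic on $\C\backslash\{0\}$, real for real $z$ and has determinant one. As the second matrix in \eqref{eqLax} is bounded in $\xi$, Weyl solutions evolve into Weyl solutions. Consequently, $\tau$, the eigenvalues and the integrals \eqref{eqNorm} are independent of time. We write $m_\pm^0$ for the functions $m_\pm$ at $(x,t)=(0,0)$, and $Y(x,t)$ for the integral of $R$ from the label of $(0,0)$ to the label of $(x,t)$.

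\section{Solitary waves and radiation}\label{secRes}

Two families of explicit waves appear in \eqref{eqMain}.

\begin{example}\label{exaSol}
For $c>1$, let $u_c$ be the even positive solution of
\[
 (c-u)^2u'^2=u^2\bigl((c-u)^2-1\bigr)
\]
with maximum $c-1$ that decays at infinity, and let $\rho_c=c/(c-u_c)$. Then $(u_c,\rho_c)(x-ct)$ is a smooth solution of \eqref{eq2CH}. For $c<-1$ we set $(u_c,\rho_c)=(-u_{|c|},\rho_{|c|})$.
\end{example}

\begin{example}\label{exaLin}
The linearization $u_t-u_{xxt}=-n_x$, $n_t=-u_x$ of \eqref{eq2CH} has the solutions $(u,n)=(\cos\theta,1)\E^{\I(x\tan\theta-t\sin\theta)}$. They satisfy $w=\E^{\I\theta}n$ and have group velocity $\cos^3\theta$. For $A\in L^2((0,\pi);2\pi\cos^2\theta\,d\theta)$ and real $\Theta$ with \eqref{eqSlow}, put
\[
 \mathcal L_tA(x)=\int_0^\pi A(\theta)\E^{\I(x\tan\theta-t\sin\theta+\Theta(t,\theta))}d\theta.
\]
By Plancherel's theorem, $\mathcal L_t$ is an isometry into $L^2(\R)$. The pair $(w,n)=\re(\mathcal L_t(\E^{\I\theta}A),\mathcal L_tA)$ has energy $\|A\|^2$, because $(\mathcal L_t(\E^{\I\theta}A))^2+(\mathcal L_tA)^2$ has integral zero. Moreover, as $t\to\infty$ we have
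\begin{align}\label{eqSP}
 \mathcal L_tA(x)=\sqrt{\frac{2\pi}{3t\sin\theta}}\,A(\theta)\,\E^{\I(\pi/4-t\sin^3\theta+\Theta(t,\theta))}\bigg|_{\cos^3\theta=x/t}+o(1)
\end{align}
in $L^2(\R)$, where the main term is zero for $|x|\geq t$.

Indeed, the main term is an isometric image of $A$ too, so we may assume that $A$ is smooth with compact support in $(0,\pi)\backslash\{\pi/2\}$. If the stationary point $\theta_0$ is near this support, substitute $\theta=\theta_0+st^{-1/2}$. By \eqref{eqSlow}, the first two derivatives of $A\E^{\I\Theta}$ in $s$ tend to zero uniformly. The range $|s|\geq L$ contributes $\OO(t^{-1/2}L^{-1})$ after two integrations by parts, and the range $|s|\leq L$ gives a Fresnel integral. So the error is uniformly $o(t^{-1/2})$. For the remaining $x$, one integration by parts gives the bound $o(t^{1/2})/(|x|+t)$.
\end{example}

The first ingredient distributes the energy between the two families. Define a probability measure $\nu$ on $\Sigma$ and a function $F$ on $(-1/2,1/2)\backslash\{0\}$ by
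\begin{align}
 d\nu & =\frac{k(\lambda)}{\pi\lambda^3}d\lambda=\frac2\pi\sin^2\theta\,d\theta, & F(\lambda) & =\int_2^{1/|\lambda|}\sqrt{s^2-4}\,ds.
\end{align}

\begin{theorem}\label{thmTF}
For every pair in $\D$ we have
\begin{align}\label{eqTF}
 \En=\int_\Sigma\log\frac1\tau\,d\nu+\sum_jF(\lambda_j).
\end{align}
\end{theorem}

In particular, $\En$ is conserved. For $v=\cos^3\theta\in(-1,1)$ let
\begin{align}\label{eqa}
 a(v) & =\biggl(\frac{2\sin\theta}{3\pi\cos^2\theta}\log\frac1\tau\biggr)^{1/2}, & r(vt,t) & =t^{-1/2}a(v)\E^{-\I t\sin^3\theta},
\end{align}
and let $a$ and $r$ vanish for $|v|\geq1$. Then $\int a^2dv$ equals the integral in \eqref{eqTF}. By \eqref{eqSP}, the radiation in \eqref{eqMain} has the components
\begin{align}\label{eqPhys}
 n & =\re\bigl(\E^{\I(\Theta+\pi/4)}r\bigr)+o(1), & w & =\re\bigl(\E^{\I(\theta+\Theta+\pi/4)}r\bigr)+o(1)
\end{align}
in $L^2(\R)$. The second ingredient compares the solution with such a wave near a single ray. With $\chi(y)=\E^{-|y|}/2$, we set
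\begin{align*}
 e_t(v) & =t^{1/2}\int_\R\chi\Bigl(\frac{x-vt}{t^{1/2}}\Bigr)d\en(x,t),\\
 D_{t,L}(v) & =\min_{\vartheta\in\R}\frac{t^{1/2}}{2L}\int_{|x-vt|<Lt^{1/2}}\bigl|n-\re(\E^{\I\vartheta}r)\bigr|^2+\bigl|w-\re(\E^{\I(\theta+\vartheta)}r)\bigr|^2dx.
\end{align*}

\begin{theorem}\label{thmRay}
For almost every $v\in(-1,1)$ we have $\liminf_{t\to\infty}e_t(v)\geq a(v)^2$. Moreover, along every sequence $t\to\infty$ for which $e_t(v)\to a(v)^2$, we have $D_{t,L}(v)\to0$ for all $L>0$.
\end{theorem}

\section{Proof of Theorem~\ref{thmTF}}\label{secTF}

We start with a version of the Poisson--Jensen formula; compare \cite{kisi}.

\begin{lemma}\label{lemPJ}
Let $f$ be real meromorphic on $\Omega$, outer in $\C_+$, and such that $\log f=\alpha+\beta z+\gamma z^2+\OO(z^3)$ near zero with real coefficients. Suppose that $F$ is summable over the zeros and over the poles of $f$. Then
\begin{align}\label{eqPJ}
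 2\kappa(z)\log f(z)=\alpha+\beta z+z^2\int_\R\frac{d\sigma(s)}{1-sz},\quad z\in\C_+,
\end{align}
with a finite real measure $\sigma$. On $[-2,2]$, it is the image of $-2\log|f|\,d\nu$ under $s=1/\lambda$. Elsewhere, $d\sigma=-\mathcal N(s)\sqrt{s^2-4}\,ds$, where $\mathcal N(s)$ is the number of zeros minus the number of poles between $0$ and $1/s$. In particular,
\begin{align}\label{eqPJ2}
 2\alpha-\gamma=\int_\Sigma\log|f|^2d\nu+\sum_{\text{zeros}}F-\sum_{\text{poles}}F.
\end{align}
\end{lemma}

\begin{proof}
With $E=1/z$, consider
\[
 G(E)=2\kappa E\log f-\alpha E-\beta-\int_\R\frac{d\sigma(s)}{E-s},
\]
extended to $\C\backslash\R$ by reflection. It is analytic and zero at $E=\infty$. The measure $\sigma$ is chosen so that $\im G$ has zero boundary values. Near a real point with $|E|>2$, the function $\im G$ is bounded. Near a point with $|E|<2$, the function $\I\kappa E$ is real analytic, and $\log f$ is the Schwarz integral of $\log|f|$ up to an imaginary constant because $f$ is outer. In both cases, $G$ continues analytically across the real line. Near $\pm2$ we have $|G|\leq C/|\im E|$, so that $G$ has at most a pole there. It has none, because $G=o(|E\mp2|^{-1})$ in the vertical direction. Hence $G=0$. Comparing the coefficients of $z^2$ in \eqref{eqPJ} gives \eqref{eqPJ2}.
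\end{proof}

We will apply this to the normalized Weyl solutions
\begin{align}\label{eqf}
 f_+ & =\frac{\psi_{+,1}(z;x,t)}{\psi_{+,1}(z;0,0)}\E^{-\I\varphi}, & f_- & =\frac{\psi_{-,2}(z;x,t)}{\psi_{-,2}(z;0,0)}\E^{\I\varphi}, & \varphi & =k\Bigl(Y-\frac t{2z}\Bigr).
\end{align}
Their zeros and poles are the poles of $m_\pm$ and of $m_\pm^0$, respectively, where common ones cancel. Invariance of the flux and of the Wronskian gives
\begin{align}\label{eqfrel}
 |f_\pm|^2 & =\frac{\im m_\pm^0}{\im m_\pm}\ \text{ on }\Sigma, & f_+f_- & =\frac{1-m_+^0m_-^0}{1-m_+m_-}.
\end{align}

\begin{lemma}\label{lemOuter}
The functions $f_\pm$ are outer in $\C_+$, and $\log f_\pm$ are real analytic near zero.
\end{lemma}

\begin{proof}
We use labels as the space variable. From \eqref{eqLax} we get
\begin{align}\label{eqlogf}
 \partial_\xi\log f_+ & =zW+(zm_+-\tfrac12)X_\xi+\kappa R, & \partial_t\log f_+ & =\tfrac12(\zeta-U-m_+).
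\end{align}
For small $|z|$, the integrated form of \eqref{eqRic} can be solved by contraction, uniformly in $\xi$ and in bounded $t$. This proves that $\log f_+$ is real analytic near zero.

Next, split $f_+$ into a factor for a path at time zero and a factor for a path with fixed label. If $T$ is the transfer matrix from $\xi_1$ to $\xi_2>\xi_1$, then
\[
 \psi_{+,1}(\xi_1)/\psi_{+,1}(\xi_2)=-T_{12}\cdot\bigl(m_+(\xi_2)-T_{22}/T_{12}\bigr),
\]
unless $X(\xi_1)=X(\xi_2)$, in which case the first factor equals one. The last bracket is a Herglotz--Nevanlinna function by \eqref{eqFlux}, and therefore outer. After a diagonal change of variables, the first equation in \eqref{eqLax} is a canonical system whose Hamiltonian has determinant $R^2$. By the Krein--de Branges theorem \cite[Theorems~4.19 and~4.26]{rem}, $T_{12}$ is a Cartwright function of exponential type $\int_{\xi_1}^{\xi_2}R\,d\xi$, and its zeros are real. Since $\kappa+\I z$ is bounded in $\C_+$, the first factor of $f_+$ is outer.

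The second factor and its reciprocal are bounded in $\C_+$ by a multiple of $1+|m_+(\xi,0)|+|m_+(\xi,t)|$. Near zero this follows from \eqref{eqlogf}. Away from zero it holds because the transfer matrix in time and $\kappa/z$ are bounded. So both belong to the Smirnov class, and the second factor is outer as well.

The claims for $f_-$ follow from \eqref{eqfrel}, because $1-m_+m_-=-m_-(m_+-1/m_-)$ is a product of Herglotz--Nevanlinna functions up to sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmTF}]
For $m=m_\pm$ define
\[
 \Z(m)=\int_\Sigma\log\frac{\im\zeta}{\im m}\,d\nu+\sum_{\text{poles of }m}F+\dot m(0)-1.
\]
We can write $m(z)=\int z(1-sz)^{-1}d\mu(s)$ with a measure $\mu$ of total mass $\dot m(0)$. The integral in $\Z(m)$ is then the relative entropy of the semicircle law with respect to $\mu$. Jensen's inequality gives
\begin{align}\label{eqZpos}
 \Z(m)\geq\dot m(0)-1-\log\dot m(0)\geq0.
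\end{align}
Moreover, $\Z$ is lower semicontinuous under weak convergence of $\mu$; see \cite[Section~5]{kisi} for the entropy term. We claim that
\begin{align}\label{eqHalf}
 \Z(m_+(\,\cdot\,;x)) & =\en([x,\infty)), & \Z(m_-(\,\cdot\,;x)) & =\en((-\infty,x)).
\end{align}

Let $t=0$ and $x>0$. By \eqref{eqlogf}, the Taylor coefficients of $\log f_+$ satisfy
\[
 2\alpha-\gamma=2Y-x-\int_0^x\dot m_+(0;s)\,ds=-\en([0,x))-\dot m_+(0;x)+\dot m_+(0;0),
\]
where we used \eqref{eqmdot} and $\en=w^2+\dip-2\rho+1$. For $f_-$, the equation $\psi_{-,2}'/\psi_{-,2}=1/2-zw-z(w^2+\dip)m_-$ gives $2\alpha-\gamma=\en([0,x))$ in the same way. Hence \eqref{eqPJ2} and \eqref{eqfrel} yield
\begin{align}\label{eqStep}
 \Z(m_\pm(\,\cdot\,;0))=\Z(m_\pm(\,\cdot\,;x))\pm\en([0,x)),
\end{align}
provided that the sums over the poles are finite. The origin can of course be replaced by any other point.

If $\en$ vanishes near $\pm\infty$, then $m_\pm=\zeta$ there. At every other point, $m_\pm$ is meromorphic in $\zeta$ near $\zeta=1$ and $\zeta=-1$ and so has finitely many poles. Thus \eqref{eqStep} proves \eqref{eqHalf} in this case. In general, we replace $(w,\dip)$ by $(0,dx)$ outside of growing intervals. The functions $m_\pm$ and the masses \eqref{eqmdot} converge, so semicontinuity gives ``$\leq$'' in \eqref{eqHalf}. Now \eqref{eqStep} is available in general, and together with \eqref{eqZpos} it gives ``$\geq$''.

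Finally, we apply \eqref{eqPJ2} to the outer function
\[
 f=\frac{1-m_+m_-}{1-\zeta^2}=\frac{\Psi_+\wedge\Psi_-}{\psi_{+,1}\psi_{-,2}(1-\zeta^2)}.
\]
The sum over its zeros is finite because zeros and poles of Herglotz--Nevanlinna functions interlace. We have $2\alpha-\gamma=\dot m_+(0)-1$ and $|f|^2=\im m_+\im m_-/(\tau(\im\zeta)^2)$ on $\Sigma$. Therefore the right-hand side of \eqref{eqTF} equals $\Z(m_+)+\Z(m_-)$, which is $\En$ by \eqref{eqHalf}.
\end{proof}

The same formulas control $f_\pm$ for large times.

\begin{lemma}\label{lemGrowth}
The functions $f_\pm$ have representations \eqref{eqPJ} in which the total variation of $\sigma$ is bounded uniformly in $(x,t)$. As $|x|+t\to\infty$, we have
\[
 |\alpha|+|\beta|+|Y-x|=o\bigl((|x|+t)^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eqZpos} and \eqref{eqHalf}, the numbers $\dot m_\pm(0)$ are uniformly bounded. They dominate the integrals of $\log^+(\im m_\pm/\im\zeta)$ with respect to $\nu$. So \eqref{eqHalf} bounds the sums over the poles and the norms of $\log(\im m_\pm/\im\zeta)$ in $L^1(\nu)$, which is the first claim.

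By \eqref{eqfrel}, the coefficients $\alpha$, $\beta$ of $f_-$ are the negatives of those of $f_+$. For $f_+$, we read off from \eqref{eqlogf} that $2\alpha=Y-x$, $\beta_\xi=W$ and $\beta_t=(1-\dot m_+(0))/2$ at fixed label. Let $K$ denote convolution with $\E^x1_{(-\infty,0]}(x)$, so that $\dot m_+(0)=1+2Kn+K\en$ and $(Kn)_x=Kn-n$. In the variables $(x,t)$ and in the sense of distributions, we then have
\[
 2\alpha_x=n,\qquad 2\alpha_t=-u-un,\qquad \beta_x=w,\qquad \beta_t=-Kn-\tfrac12K\en-uw.
\]
It follows that
\[
 (\partial_t\pm\partial_x)(2\alpha\pm\beta)=\partial_x(u\mp Kn)-un\mp uw\mp\tfrac12K\en.
\]
Here $u\mp Kn$ is bounded in $L^2(\R)$ and the last three terms are bounded in $L^1(\R)$. Mollifying in $x$ at a scale $\ell\geq1$ changes $2\alpha\pm\beta$ by $\OO(\ell^{1/2})$ and makes the right-hand side $\OO(1/\ell)$. The choice $\ell=(1+t)^{2/3}$ gives
\[
 (2\alpha\pm\beta)(x,t)=\int_0^{x\mp t}(n\pm w)(s,0)\,ds+\OO\bigl((1+t)^{1/3}\bigr).
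\]
The integral is $o((|x|+t)^{1/2})$ because the integrand belongs to $L^2(\R)$.
\end{proof}

\section{Proof of Theorem~\ref{thmRay}}\label{secRay}

The core of the proof is a rigidity property of Dirac systems. We write $[p]=|p_1|^2-|p_2|^2$ for $p\in\C^2$ and denote the Pauli matrices by $\sigma_1$ and $\sigma_3$. Note that $|[p][p']|\leq|p\wedge p'|^2$ when $[p]$ and $[p']$ have opposite signs. In this section, a prime on a matrix function denotes differentiation in $\eta$.

\begin{lemma}\label{lemRigid}
Let $b>0$ and $q\in L^1_\loc(\R)$. Suppose that $\M(\eta,y)$ is entire in $\eta$ with $\det\M=1$ and $\M(\eta^\ast,y)=\sigma_1\M(\eta,y)^\ast\sigma_1$ (entrywise conjugation), and that
\begin{align}\label{eqDirac}
 \partial_y\M & =(\I\eta\sigma_3+\mathsf q)\M, & \mathsf q & =\begin{pmatrix}0&q\\q^\ast&0\end{pmatrix}.
\end{align}
Assume that there are vectors $p_\pm$ with $[p_\pm]=\pm1$ such that
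\begin{align}\label{eqTwo}
 \pm[\M(\eta,y)p_\pm] & \geq\E^{\mp2\im\phi}, & \phi & =\eta y+b\eta^2/2,
\end{align}
for all $\eta\in\C_+$ and $y\in\R$. Then
\[
 q(y)=q_0\E^{-\I y^2/b}\quad\text{with}\quad |q_0|^2=\frac{1}{\pi b}\log|p_+\wedge p_-|^2.
\]
\end{lemma}

\begin{proof}
Let $\mathsf N$ be the matrix with columns $N_\pm=\E^{\mp\I\phi}\M p_\pm$. Its determinant is constant, so \eqref{eqTwo} implies
\begin{align}\label{eqNb}
 1\leq\pm[N_\pm]\leq|p_+\wedge p_-|^2.
\end{align}
The quotients $S_+=N_{+,2}/N_{+,1}$ and $S_-=N_{-,1}/N_{-,2}$ map $\C_+$ into the unit disc. Integrating the Riccati equation $\partial_yS_+=q^\ast-2\I\eta S_+-qS_+^2$ gives
\begin{align}\label{eqS}
 |S_+(\eta,y)|\leq\E^{-2\im\eta}+2\int_0^1\E^{-2s\im\eta}|q(y+s)|\,ds,
\end{align}
and similarly for $S_-$. Hence $S_\pm\to0$ as $\im\eta\to\infty$, and $\mathsf N$ is bounded for large $\im\eta$ by \eqref{eqNb}. In all of $\C_+$, the Schwarz--Pick lemma and \eqref{eqNb} give $\|\mathsf N\|^2\leq C(1+|\eta|^2)/\im\eta$.

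Consider the entire function
\begin{align}\label{eqL}
 \mathsf L=\M'\M^{-1}=\mathsf N'\mathsf N^{-1}+\frac{\I(y+b\eta)}{1-S_+S_-}\begin{pmatrix}1+S_+S_-&-2S_-\\2S_+&-1-S_+S_-\end{pmatrix}.
\end{align}
By Cauchy's estimates and symmetry, $\|\mathsf L\|\leq C(1+|\eta|)^C(1+|\im\eta|^{-C})$ off the real line. The sub-mean value inequality for $\log\|\mathsf L\|$ then shows that $\mathsf L$ is a polynomial in $\eta$. As $\eta\to\I\infty$ we have $\mathsf N'\mathsf N^{-1}=\OO(1/\eta)$, so $\mathsf L=\I b\eta\sigma_3+\mathsf L_0(y)$.

Compatibility with \eqref{eqDirac} means that $\partial_y\mathsf L=\I\sigma_3+[\I\eta\sigma_3+\mathsf q,\mathsf L]$, where the bracket is the commutator. The coefficient of $\eta$ shows that $\mathsf L_0=\I d(y)\sigma_3+b\,\mathsf q$ with a scalar function $d$. The constant term gives $\partial_yd=1$ and $b\,\partial_yq=-2\I dq$. In particular, $q$ is locally bounded, so that $S_\pm=\OO(1/\eta)$ as $\eta\to\I\infty$ by \eqref{eqS}. The diagonal of \eqref{eqL} now yields $d(y)=y$, and thus $q(y)=q_0\E^{-\I y^2/b}$.

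At $y=0$ we have obtained the parabolic cylinder system $\M'=b(\I\eta\sigma_3+\mathsf q(0))\M$. With $\delta=b|q_0|^2/2$, its formal solutions are
\[
 \E^{\I b\eta^2/2}\eta^{-\I\delta}\bigl((1,0)+\OO(1/\eta)\bigr),\qquad \E^{-\I b\eta^2/2}\eta^{\I\delta}\bigl((0,1)+\OO(1/\eta)\bigr).
\]
The solution $\M p_+$ decays along $\arg\eta=\pi/4$, and $\M p_-$ decays along $\arg\eta=3\pi/4$. Hence they are asymptotic to multiples $C_+$ and $C_-$ of these formal solutions in the sectors $-\pi/2<\arg\eta<\pi$ and $0<\arg\eta<3\pi/2$, respectively \cite[Chapter~IV]{wa}. For real $\eta$ we have $[\M p_\pm]=\pm1$. Letting $\eta\to+\infty$ gives $|C_+|=1$, and letting $\eta\to-\infty$ gives $|C_-|=\E^{\pi\delta}$. Evaluating the Wronskian as $\eta\to\I\infty$, we find $|p_+\wedge p_-|=\E^{\pi\delta}$.
\end{proof}

For compactness, we use Levinson's theorem \cite[Section~VII.D.7]{ko} in the following form: a family of analytic functions on a disc centered at zero that satisfy $\log|G(\eta)|\leq C/|\im\eta|$ is normal.

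\begin{proof}[Proof of Theorem~\ref{thmRay}]
Fix $v=\cos^3\theta\neq0$ and $\lambda=1/(2\cos\theta)$ such that $m_\pm^0$ have non-tangential limits in $\C_+$ at $\lambda$, the point $\lambda$ is a Lebesgue point of $\log\im m_\pm^0$, and $v$ is a Lebesgue point of $a$ in the $L^2$ sense. By \eqref{eqHalf}, this holds for almost every $v$. Take a sequence $t\to\infty$ along which $e_t(v)$ is bounded. We pass to subsequences without further notice.

Continue $k$ and $\zeta$ analytically from $\C_+$ to a neighborhood of $\lambda$, put $k_0=k(\lambda)$, and introduce the variables $y$ and $\eta$ by
\[
 x=vt+yt^{1/2},\qquad k(z)=k_0+\eta t^{-1/2}.
\]
Since $\dot k(\lambda)>0$, the point $z$ tends to $\lambda$ non-tangentially in $\C_+$ for fixed $\eta\in\C_+$. As a function of $k$, the quotient $k/(2z)$ has first derivative $v$ and second derivative $-b$ at $k_0$, where $b=6\sin\theta\cos^4\theta$. Together with Lemma~\ref{lemGrowth}, this gives
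\begin{align}\label{eqphi}
 \im\varphi\to\im(\eta y+b\eta^2/2),
\end{align}
locally uniformly in $\eta$.

\emph{Step 1: The limiting system.} The functions $\tilde n=t^{1/2}n$ and $\tilde w=t^{1/2}w$ of $y$ are bounded in $L^2(\R;\chi\,dy)$. So we may assume that
\[
 \tilde n\rightharpoonup n_0,\qquad\tilde w\rightharpoonup w_0,\qquad 2\tilde n\E^{-2\I k_0x}\rightharpoonup n_1,\qquad 2\tilde w\E^{-2\I k_0x}\rightharpoonup w_1
\]
weakly. Put $\mathcal A=(n_1+\E^{-\I\theta}w_1)/2$. Let $\Gamma(z)$ be the matrix with columns $(1,\zeta)$ and $(1,1/\zeta)$, and set
\[
 \M_t(\eta,y)=\E^{-\I k_0x\sigma_3}\Gamma(z)^{-1}M(z;x,t)\Gamma(z).
\]
This matrix has the symmetry required in Lemma~\ref{lemRigid}. Conjugation by $\Gamma$ turns the coefficient matrix of \eqref{eqSys} into
\[
 \I k\sigma_3+\frac{\I z^2}{k}\begin{pmatrix}n+w/(2z)&n+w/\zeta\\-n-\zeta w&-n-w/(2z)\end{pmatrix}+\OO(1)\,\en,
\]
and $z^2/k=1/\sin2\theta$ at $z=\lambda$. The measure $\en$ has mass $\OO(t^{-1/2})$ on bounded intervals in $y$, and the other terms converge weakly in $L^2_\loc$ after rescaling. By Gronwall's lemma and Helly's theorem, the transfer matrices in $y$ converge to those of the system with coefficient matrix
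\begin{align}\label{eqLim}
 \begin{pmatrix}\I(\eta+V)&q\\q^\ast&-\I(\eta+V)\end{pmatrix},\qquad q=\frac{\I\mathcal A}{\sin2\theta},\qquad V=\frac{n_0+w_0\cos\theta}{\sin2\theta}.
\end{align}
Solutions $p$ of this system satisfy $\partial_y[p]=-2\im\eta\,|p|^2$, and we have $\langle\Gamma(\lambda)p\rangle=[p]\sin\theta$. Since $\Psi_+$ has positive flux at $y+1$, it follows that $\langle\Psi_+\rangle\geq C^{-1}|\Psi_+|^2$ at $y$ for large $t$. The same argument applies to $\Psi_-$. In other words, for fixed $\eta\in\C_+$ and $y$, the values $m_\pm(z;x,t)$ stay in a compact subset of $\C_+$.

\emph{Step 2: Two inequalities.} Let $J$ be a compact interval in the interior of $\Sigma$ with center $\lambda$, and let $\Po[g]$ be the Poisson integral of $g1_J$. Divide \eqref{eqPJ} by $2\kappa$. The contribution of $J$ is the integral of $\log|f(\lambda')|$ against the kernel
\[
 \frac1{\pi\I}\,\frac{z^2k(\lambda')}{\lambda'^2k(z)}\,\frac1{\lambda'-z}.
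\]
This kernel differs from $1/(\pi\I(\lambda'-z))$ by a function that is analytic in $z$ near $\lambda$ and purely imaginary for real $z$. All other contributions have these two properties as well. Hence
\[
 \log|f(z)|=\Po[\log|f|](z)+\OO\bigl((|\alpha|+|\beta|+\|\sigma\|)\im z\bigr).
\]
By Lemma~\ref{lemGrowth} and \eqref{eqfrel}, we conclude that
\begin{align}\label{eqLoc}
 \log|f_\pm(z)|^2=\Po[\log\im m_\pm^0](z)-\Po[\log\im m_\pm](z)+o(1),
\end{align}
uniformly for bounded $\eta\in\C_+$. For fixed $\eta$, the first term tends to $\log\im m_\pm^0(\lambda)$. Moreover, $\Po[1](z)\to1$ and $\Po[\im m_\pm](z)\leq\im m_\pm(z)$. By Jensen's inequality and Step~1, this gives $\Po[\log\im m_\pm](z)\leq\log\im m_\pm(z)+o(1)$. Therefore,
\begin{align}\label{eqJen}
 \liminf|f_\pm(z)|^2\,\im m_\pm(z)\geq\im m_\pm^0(\lambda).
\end{align}

\emph{Step 3: Compactness.} Let $y=0$. At $\eta=\I$, the integrals $\Po[|\log\im m_\pm^0|]$ and $\Po[\log^+\im m_\pm]$ are bounded. So is $f_+f_-$, by \eqref{eqfrel} and the inequality $|1-m_+m_-|^2\geq4\,\im m_+\im m_-$. Adding the two identities \eqref{eqLoc}, we see that $\Po[|\log\im m_\pm|]$ is bounded at $\eta=\I$ too. Harnack's inequality now bounds $|\log|f_\pm||$ by $C/\im\eta$ on bounded subsets of $\C_+$. The same bound holds for $m_\pm$, $m_\pm^0$ and $1/\im m_\pm^0$. Since
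\begin{align}\label{eqM}
 M\begin{pmatrix}1&m_-^0\\m_+^0&1\end{pmatrix}=\begin{pmatrix}1&m_-\\m_+&1\end{pmatrix}\begin{pmatrix}f_+\E^{\I\varphi}&0\\0&f_-\E^{-\I\varphi}\end{pmatrix},
\end{align}
we obtain $\log\|\M_t(\eta,0)\|\leq C/|\im\eta|$ on bounded sets, using \eqref{eqphi} and symmetry. By Levinson's theorem and Step~1, we may assume that $\M_t$ converges to a solution $\M$ of the system \eqref{eqLim} that is entire in $\eta$.

Let $p_+$ and $p_-$ be the multiples of $\Gamma(\lambda)^{-1}(1,m_+^0(\lambda))$ and $\Gamma(\lambda)^{-1}(m_-^0(\lambda),1)$ with $[p_\pm]=\pm1$. Then $|p_+\wedge p_-|^2=1/\tau(\lambda)$ by \eqref{eqtau}. Taking the flux of the columns in \eqref{eqM} and using \eqref{eqphi} and \eqref{eqJen}, we get \eqref{eqTwo}. Multiplication from the left by $\exp(-\I\sigma_3\int_0^yV)$ removes $V$ from \eqref{eqLim} and does not affect \eqref{eqTwo}. Thus Lemma~\ref{lemRigid} applies. As $\sin^2(2\theta)\log(1/\tau)/(\pi b)=a(v)^2$, it shows that
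\begin{align}\label{eqA}
 \mathcal A(y)=a(v)\exp\biggl(\I\vartheta-\frac{\I y^2}b+2\I\int_0^yV\biggr)
\end{align}
for some $\vartheta\in\R$.

\emph{Step 4: The energy.} Write $\tilde n=n_0+\re(n_1\E^{2\I k_0x})+n_2$ and $\tilde w=w_0+\re(w_1\E^{2\I k_0x})+w_2$. By the Riemann--Lebesgue lemma, the terms in each sum are asymptotically orthogonal in $L^2(\R;\chi\,dy)$. With norms taken in this space, we get
\[
 e_t(v)\geq\|\mathcal A\|^2+\tfrac14\|n_1-\E^{-\I\theta}w_1\|^2+\|n_0\|^2+\|w_0\|^2+\|n_2\|^2+\|w_2\|^2+o(1).
\]
Since $\|\mathcal A\|=a(v)$, this proves the first claim.

If $e_t(v)\to a(v)^2$, then $n_0=w_0=V=0$, $n_1=\mathcal A$ and $w_1=\E^{\I\theta}\mathcal A$, and the remainders $n_2$, $w_2$ tend to zero. Taylor's formula shows that the phase of $r$ is $2k_0x-y^2/b+o(1)$ up to a constant depending on $t$, locally uniformly in $y$. By \eqref{eqA} and the Lebesgue point property of $a$, we obtain $D_{t,L}(v)\to0$. As every subsequence contains a further one with this property, the second claim follows.
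\end{proof}

\section{Proof of Theorem~\ref{thmMain}}\label{secMain}

It remains to account for the energy of the eigenvalues. The proof of the next lemma completes a square in the Riccati equation, in the manner of Benguria and Loss \cite{belo}.

\begin{lemma}\label{lemSol}
If $\lambda\in(-1/2,1/2)$ is an eigenvalue for a pair in $\D$, then $\En\geq F(\lambda)$. If equality holds, then $\dip_\sing=0$ and $(u,\rho)$ is a translate of $(u_c,\rho_c)$ with $c=1/(2\lambda)$.
\end{lemma}

\begin{proof}
By the symmetry $(u,z,\psi_2)\mapsto(-u,-z,-\psi_2)$, we may assume that $\lambda>0$. Put $p=\zeta(\lambda)\in(0,1)$. The quotient $m=\psi_2/\psi_1$ of the eigenfunction solves \eqref{eqRic} and tends to $1/p$ at $-\infty$ and to $p$ at $+\infty$. Let $x_\ast$ be the last zero of $\psi_1$, or $-\infty$ if there is none. If $x_\ast$ is finite, then $m\to+\infty$ as $x\downarrow x_\ast$. Hence the function
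\[
 \Lambda(x)=\int_{m(x)}^\infty(2c-s-1/s)1_{[p,1/p]}(s)\,ds
\]
goes from $0$ to $F(\lambda)$ on $(x_\ast,\infty)$. Where $p<m<1/p$, put $\mu=\lambda(m+1/m)$. Then \eqref{eqRic} gives
\[
 w^2+n^2-\Lambda'=\mu\bigl((w+m-m/\mu)^2+(\rho-1/\mu)^2\bigr)
\]
almost everywhere on this set, and $\Lambda'=0$ almost everywhere off it. The singular part of $d\Lambda$ is at most $(1-2\lambda)\dip_\sing$. This proves the inequality.

In the case of equality, $\en$ vanishes on $(-\infty,x_\ast]$. Then $\psi_1$ is an exponential there, and so $x_\ast=-\infty$. Furthermore, $\dip_\sing=0$, we have $(w,\rho)=(m/\mu-m,1/\mu)$ where $p<m<1/p$, and $(w,\rho)=(0,1)$ elsewhere. So $m$ solves an autonomous, locally Lipschitz equation with equilibria $p$ and $1/p$. It must therefore stay between them and satisfy $m'=m-m/\mu$. One checks that $u=c-(m+1/m)/2$ solves $u+u'=w$ and the equation in Example~\ref{exaSol}, and that $\rho=c/(c-u)$.
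\end{proof}

\begin{lemma}\label{lemPos}
Let $\Psi$ be a real eigenfunction for $\lambda_j$ that evolves by \eqref{eqLax}. If the point $\tilde x_j(t)$ satisfies $|\Psi(\tilde x_j(t),t)|\geq\frac12\sup|\Psi(\,\cdot\,,t)|$, then $\tilde x_j(t)=c_jt+o(t^{1/2})$.
\end{lemma}

\begin{proof}
Choose the initial values of $\Psi_\pm$ at $(0,0)$ analytic and non-zero on a small disc around $\lambda_j$. Then $\Psi_\pm\E^{\mp\I\varphi}$ is analytic on this disc. We have $|m_\pm|\leq C/|\im z|$ there, as $\dot m_\pm(0)$ is bounded. Together with \eqref{eqPJ}, this gives
\[
 \log|\Psi_\pm\E^{\mp\I\varphi}|\leq C\biggl(1+|\alpha|+|\beta|+\log\frac1{|\im z|}+\int_\R\frac{d|\sigma|(s)}{|1-sz|}\biggr).
\]
The last two terms have bounded means over the disc. By subharmonicity and Lemma~\ref{lemGrowth}, we obtain
\[
 |\Psi(x,t)|\leq\exp\Bigl(-\kappa(\lambda_j)|x-c_jt|+o\bigl((|x|+t)^{1/2}\bigr)\Bigr).
\]
Thus the region $|x-c_jt|\geq t^{1/2}$ contributes $o(1)$ to the positive constant \eqref{eqNorm}. This forces $\sup|\Psi(\,\cdot\,,t)|\geq C^{-1}t^{-1/4}$, and the claim follows from the same estimate.
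\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Put $\En_0=\int a^2dv$, so that $\En=\En_0+\sum_jF(\lambda_j)$.

\emph{Step 1: Lower bounds near the solitary waves.} Fix $j$ and translate the solution by $\tilde x_j(t)$. Every sequence $t\to\infty$ has a subsequence along which $w\rightharpoonup w_\infty$ and $n\rightharpoonup\bar n$ weakly in $L^2(\R)$, and $w^2+\dip$ converges vaguely to a measure $w_\infty^2+\dip_\infty$. Then $\dip_\infty\geq(1+\bar n)^2dx$, and $\en$ converges vaguely to
\[
 \bar\en=\en_\infty+2(n_\infty-\bar n)\,dx\geq\en_\infty,
\]
where $n_\infty$ and $\en_\infty$ belong to $(w_\infty,\dip_\infty)$. In particular, the limit defines a pair in $\D$.

Normalize the eigenfunction to have length one at $\tilde x_j(t)$. It is then bounded by two. Along a subsequence, $\psi_1$ converges locally uniformly and $\psi_2$ converges almost everywhere. The limit is a bounded solution of \eqref{eqSys} with the limiting coefficients, and it is non-trivial by Gronwall's lemma. So $\lambda_j$ is an eigenvalue of the limiting pair. By Lemma~\ref{lemSol}, we have $\bar\en(\R)\geq F(\lambda_j)$, and equality implies that $(w_\infty,\bar n)$ belongs to a translate of the solitary wave with speed $c_j$.

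\emph{Step 2: The radiation.} The speeds $c_j$ are distinct and $|c_j|>1$. Hence Step~1 and Lemma~\ref{lemPos} show that, for every $N$ and all small $\varepsilon>0$, the energy in $|x|\leq(1+\varepsilon)t$ is at most $\En-\sum_{j\leq N}F(\lambda_j)+o(1)$. It follows that
\[
 \limsup_{t\to\infty}\int_{-1}^1e_t(v)\,dv\leq\En_0=\int_{-1}^1a(v)^2dv.
\]
On the other hand, the positive part of $a^2-e_t$ tends to zero in $L^1(-1,1)$ by Theorem~\ref{thmRay} and dominated convergence. Therefore $e_t\to a^2$ in $L^1(-1,1)$.

Every sequence of times now has a subsequence along which $e_t\to a^2$ almost everywhere. So Theorem~\ref{thmRay} implies that $D_{t,L}\to0$ in measure. Since $D_{t,L}$ is bounded by a multiple of $e_t$ plus local means of $a^2$, it is uniformly integrable and tends to zero in $L^1(-1,1)$. This remains true for $L=L(t)\to\infty$, provided that $L(t)$ grows slowly enough.

Consider the partitions of $\R$ into intervals of length $2Lt^{1/2}$. For each interval with center in $(-t,t)$, choose the best phase $\vartheta\in[0,2\pi)$. Averaged over all translates of the partition, the sum of the squared $L^2$ errors equals $\int_{-1}^1D_{t,L}\,dv$. We may thus select a partition for which this sum tends to zero.

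Smooth the resulting step function of $v=x/t$, changing it only on a fraction $L^{-1/2}$ of each interval. Its first two derivatives in $v$ are then $\OO((t/L)^{1/2})$ and $\OO(t/L)$. The additional error tends to zero because $a\in L^2$. Composing with $v=\cos^3\theta$ and subtracting $\pi/4$, we obtain a function $\Theta$ that satisfies \eqref{eqSlow}. Let $\mathcal R(t)$ be the pair $(w,n)$ of the integral term in \eqref{eqMain}, and let $\mathcal X(t)$ be that of the solution. By \eqref{eqPhys}, we have $\mathcal X-\mathcal R\to0$ in $L^2$ on $|x|\leq(1-\varepsilon)t$ for every $\varepsilon>0$. The energy of $\mathcal R$ outside of this interval tends to a limit that vanishes as $\varepsilon\to0$. Consequently,
\begin{align}\label{eqCorr}
 \|\mathcal R\|^2 & =\En_0, & (\mathcal X,\mathcal R) & \to\En_0
\end{align}
in $L^2(\R)\times L^2(\R)$.

\emph{Step 3: Conclusion.} By \eqref{eqCorr}, the energy in $|x|\leq t$ is at least $\En_0-o(1)$. Together with the lower bounds for all other eigenvalues, this forces $\bar\en(\R)=F(\lambda_j)$ for every limit in Step~1. Let $\mathcal S_j(t)$ be the pair $(w,n)$ of the solitary wave with speed $c_j$ centered at $x_j(t)$, where $x_j(t)$ is chosen within distance $t^{1/4}$ of $\tilde x_j(t)$ so as to maximize $(\mathcal X,\mathcal S_j)$. Then Step~1 shows that
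\[
 \liminf_{t\to\infty}(\mathcal X,\mathcal S_j)\geq F(\lambda_j)=\|\mathcal S_j\|^2.
\]
As $\mathcal R,\mathcal S_1,\mathcal S_2,\ldots$ are asymptotically orthogonal and $\|\mathcal X\|^2+\dip_\sing(\R)=\En$, we get
\[
 \limsup_{t\to\infty}\Bigl(\Bigl\|\mathcal X-\mathcal R-\sum_{j\leq N}\mathcal S_j\Bigr\|^2+\dip_\sing(\R)\Bigr)\leq\En-\En_0-\sum_{j\leq N}F(\lambda_j)=\sum_{j>N}F(\lambda_j)
\]
for every $N$. It remains to let $N=N(t)$ grow slowly enough.
\end{proof}

\section{The nonlinear Schr\"odinger equation}\label{secNLS}

Lemma~\ref{lemRigid} does not refer to the Camassa--Holm system. We finish by applying it to the equation
\begin{align}\label{eqNLS}
 \I q_t+q_{xx}=2|q|^2q,
\end{align}
which is globally well-posed in $L^2(\R)$ and conserves the norm \cite{ts}. Its isospectral problem is
\[
 \Psi_x=\begin{pmatrix}\I k&q^\ast\\q&-\I k\end{pmatrix}\Psi.
\]
For $k\in\C_+$, let $S_+=\psi_{+,2}/\psi_{+,1}$ and $S_-=\psi_{-,1}/\psi_{-,2}$ be formed from its Weyl solutions at $(x,t)=(0,0)$. These functions map $\C_+$ into the unit disc. On the real line we set
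\[
 \tau=\frac{(1-|S_+|^2)(1-|S_-|^2)}{|1-S_+S_-|^2}.
\]

\begin{theorem}\label{thmNLS}
For every solution of \eqref{eqNLS} with initial data in $L^2(\R)$, there are smooth real-valued functions $\Theta(t,\cdot\,)$ on $\R$ that satisfy \eqref{eqSlow} and
\[
 q(x,t)=\biggl(\frac1{4\pi t}\log\frac1{\tau(-x/4t)}\biggr)^{1/2}\exp\biggl(\frac{\I x^2}{4t}+\I\Theta\Bigl(t,\frac xt\Bigr)\biggr)+o(1)
\]
in $L^2(\R)$ as $t\to\infty$.
\end{theorem}

\begin{proof}
We use the half-line trace formula of Sylvester and Winebrenner \cite{sywi} (see \cite{de} for complex potentials): for square integrable data, one has
\begin{align}\label{eqSW}
 -\int_\R\log(1-|S_\pm|^2)\,dk=\pi\|q(\,\cdot\,,0)\|^2_{L^2(\R_\pm)}.
\end{align}
Since $S_\pm$ belong to the Hardy space $H^2$ by \eqref{eqS}, the product $S_+S_-$ belongs to $H^1$. On every line $\im k=\varepsilon>0$, the function $\log|1-S_+S_-|$ has integral zero and is at most $|S_+S_-|$. So $\log(1-S_+S_-)$ belongs to $H^1$ as well, and its integral over $\R$ vanishes. With $a(v)^2=\log(1/\tau(-v/4))/(4\pi)$, we obtain $\int_\R a^2dv=\|q\|^2_{L^2}$.

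Let $\Po$ now be the Poisson integral over $\R$ and define
\[
 K_\pm(k)=\log(1-|S_\pm(k)|^2)-\Po[\log(1-|S_\pm|^2)](k),\quad k\in\C_+.
\]
These functions tend to zero non-tangentially almost everywhere. They also depend continuously on the initial data in $L^2(\R)$, locally uniformly in $\C_+$. Indeed, $S_\pm$ do so by the limit point property, and hence their boundary values converge weakly. By convexity, $-\int g\log(1-|S_\pm|^2)\,dk$ is lower semicontinuous for every bounded $g\geq0$. Applying this to $g$ and to $\sup g-g$ and using \eqref{eqSW} gives continuity.

For Schwartz data, there is an entire fundamental matrix $M$ of the Lax pair with $M=I$ at $(0,0)$. There are also Jost solutions $\Psi_\pm=\E^{\pm\I\varphi}N_\pm$ of the Lax pair, where $\varphi=kx+2k^2t$ and $N_\pm$ tend to the two unit vectors as $x\to\pm\infty$. For $k\in\C_+$, the function $[N_+]$ is non-increasing in $x$ and $-[N_-]$ is non-decreasing. Therefore,
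\begin{align}\label{eqJost}
 1\leq\pm[N_\pm]\leq|N_+\wedge N_-|^2,
\end{align}
where the Wronskian is independent of $(x,t)$. Since $N_{+,1}$ and $N_{-,2}$ are outer, we have $\pm[N_\pm]=\E^{K_\pm}$ at $(0,0)$.

Fix $v=-4\lambda$ such that $v$ is a Lebesgue point of $a$ in the $L^2$ sense and such that, non-tangentially at $\lambda$, the functions $S_\pm$ have limits in the open unit disc and $K_\pm\to0$. Define $e_t(v)$ with $|q|^2dx$ in place of $\en$, and take a sequence $t\to\infty$ along which it is bounded. For each $t$ in this sequence, choose Schwartz data so close to the given ones that the two solutions differ by at most $1/t$ in $L^2(\R)$ at time $t$, and that $S_\pm$ and $K_\pm$ change by at most $1/t$ on the set $\{|k|\leq t,\ \im k\geq1/t\}$. For these smooth solutions put
\[
 \M_t(\eta,y)=\E^{-\I\lambda x\sigma_3}M(\lambda+\eta t^{-1/2};x,t),\qquad x=vt+yt^{1/2}.
\]
Then $\im\varphi=\im(\eta y+2\eta^2)$, and $\M_t$ solves \eqref{eqDirac} with the potential $t^{1/2}q^\ast\E^{-2\I\lambda x}$. We may assume that this potential converges weakly in $L^2(\R;\chi\,dy)$.

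At $\eta=\I$, the Wronskian in \eqref{eqJost} is bounded, as one sees by evaluating it at $(0,0)$. The quotients of the components of $N_\pm$ stay in a compact subset of the unit disc, as in Step~1 of Section~\ref{secRay}. Hence \eqref{eqJost} and Harnack's inequality give $\log\|\M_t(\eta,0)\|\leq C/|\im\eta|$ on bounded sets, and we can pass to an entire limit by Levinson's theorem. Up to unimodular factors, the vectors $N_\pm$ at $(0,0)$ converge to constant vectors $p_\pm$ with $[p_\pm]=\pm1$ and $|p_+\wedge p_-|^2=1/\tau(\lambda)$. So \eqref{eqJost} implies \eqref{eqTwo} with $b=4$.

By Lemma~\ref{lemRigid}, the weak limit of the potential is $a(v)\E^{\I\vartheta-\I y^2/4}$. It follows that $\liminf e_t(v)\geq a(v)^2$, and that the convergence is strong when $e_t(v)\to a(v)^2$. Since $\int_\R e_t\,dv=\|q\|^2_{L^2}=\int_\R a^2dv$, we have $e_t\to a^2$ in $L^1(\R)$. Finally, $x^2/4t$ and $-2\lambda x+y^2/4$ differ by a constant depending on $t$. The function $\Theta$ is now constructed exactly as in Step~2 of Section~\ref{secMain}.
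\end{proof}

\end{document}
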